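\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}

\title{Essential Dimension of \'Etale Coverings and the Shafarevich Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This work determines how many parameters the finite \'etale coverings of a complex projective manifold require. Their essential dimension reaches the dimension of the algebraic Shafarevich variety and, after one finite \'etale base change, never exceeds it. The same method shows that for any polarized integral variation of Hodge structure the coverings of large level have essential dimension at least the dimension of the period image, and that an irreducible locally symmetric variety of higher rank has only finitely many compressible connected coverings.
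\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the number of parameters on which a finite \'etale covering of a complex algebraic variety really depends. This number, the essential dimension of Buhler and Reichstein \cite{BR}, is the least dimension of a variety from which the covering can be pulled back by a rational map. When it equals the dimension of the base, the covering is called incompressible. We ask how large it becomes on deep coverings of a fixed variety (section \ref{section:formulation} contains the precise questions).

Most known lower bounds come from examining one prime $p$ at a time. The fixed point method of Reichstein and Youssin \cite{RY} looks for abelian $p$-groups of large rank with a fixed point. Brosnan and Fakhruddin \cite{BF} applied it to congruence coverings of moduli spaces and of locally symmetric varieties with suitable cusps; see also \cite{Chen} for mixed Shimura varieties. Farb, Kisin and Wolfson \cite{FKW1,FKW2} reduce modulo $p$ instead. In this way they treated many Shimura varieties, compact ones among them, and the mod $p$ homology coverings of projective manifolds for large $p$. Brosnan and Fakhruddin conjectured that for every integral variation of Hodge structure the coverings of high $p$-power level have essential dimension at $p$ no smaller than the dimension of the period image. Outside the Hermitian case their main evidence is a theorem of Nori, which concerns the integral local system and not its finite quotients.

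These methods need either a boundary or arithmetic information about the covering, and in general one has neither. Koll\'ar and Zhuang \cite{KZ} found a global argument for isogenies: they described the rational images of an abelian variety and bounded the abelian groups that act on them. They pointed out that their argument says little about varieties of general type, and asked for an extension to that setting.

Here we give an argument that applies to every smooth quasi-projective variety. Suppose that a Galois covering is pulled back from a variety $Y$ with an action of the Galois group. We fiber $Y$ repeatedly until we reach a variety of general type. The part of the group that is lost on the way is almost polycyclic, of length at most twice the dimension that is lost. The variety of general type, on the other hand, is visible on the base through tensors of a fixed weight, so it can be attached to the base in only boundedly many ways. As a result finitely many fibrations of the base control all its coverings at once.

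Sections \ref{section:notations}--\ref{section:finiteness} prove this finiteness theorem, and sections \ref{section:formulation}--\ref{section:symmetric} apply it. In section \ref{section:projective} we show that the essential dimension of the coverings of a projective manifold is governed by its algebraic Shafarevich variety. In particular a manifold with generically large algebraic fundamental group has an incompressible covering. In section \ref{section:congruence} we prove the inequality of Brosnan and Fakhruddin for ordinary essential dimension, for all polarized integral variations and all large levels. We do not prove their stronger statement at $p$. In section \ref{section:symmetric} we treat locally symmetric varieties, and exhibit incompressible coverings that no argument at a single prime can detect.

Two theorems from preprints of 2026 are essential for us: the existence of good minimal models \cite{OAI,HJL} and the theorem of Guo, Song and Sturm on singular Ricci-flat metrics \cite{GSS}. They are stated in section \ref{section:varieties}, which is the only place where they are invoked.

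\section{Notations}
\label{section:notations}

\subsection{Coverings and fibrations}

Varieties are irreducible and defined over $\C$. Throughout, $U$ is a smooth quasi-projective variety and $X$ is a smooth projective one. A \textit{covering} is a finite \'etale morphism, whose total space may be disconnected. Its monodromy is a surjection $\rho:\pi_1(U)\to G$ onto a finite group, and $U_\rho$ denotes the connected Galois covering with group $G$. The \textit{essential dimension} of a covering is the least $k$ such that over a dense open subset of $U$ it is pulled back from a covering of a variety of dimension $k$.

A \textit{fibration} of $U$ is a dominant rational map $f:U\dashrightarrow Z$ with irreducible general fiber. Any rational map determines a fibration: take for $\C(Z)$ the algebraic closure in $\C(U)$ of the function field of the image. A fibration restricts to a smooth morphism $U^\circ\to Z^\circ$ of dense open subsets which is a topological fiber bundle \cite{Ver}. We write $H_f$ for the image in $\pi_1(U)$ of the fundamental group of a fiber of this bundle. Removing a proper closed algebraic subset from a smooth variety induces a surjection of fundamental groups. Therefore $H_f$ is a normal subgroup and does not depend on the choices. It is finitely generated.

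\begin{lemma}
\label{lemma:ed}
The essential dimension of a covering with monodromy $\rho:\pi_1(U)\to G$ is the least value of $\dim Z$ over the fibrations $f:U\dashrightarrow Z$ with $\rho(H_f)=1$. For any such fibration $U_\rho$ admits a dominant equivariant rational map to a variety of dimension $\dim Z$ with a faithful action of $G$.
\end{lemma}

\begin{proof}
A covering pulled back by a rational map is trivial on the general fiber of the corresponding fibration. Conversely, if $\rho(H_f)=1$, then the restriction of $\rho$ to $\pi_1(U^\circ)$ factors through $\pi_1(Z^\circ)$. By the Riemann existence theorem the given covering and $U_\rho$ are pulled back from coverings of $Z^\circ$. The second of these is the required $G$-variety.
\end{proof}

So the essential dimension depends only on $\rho$, and we denote it by $\ed\rho$. It can only grow when the kernel of $\rho$ is made smaller.

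\subsection{The type of a finite group}

\begin{definition}
A finite group is \textbf{of type $(c,r)$} if it has a subnormal series in which at most $r$ factors are marked, the marked factors are cyclic, and the product of the orders of the other factors is at most $c$.
\end{definition}

The type is inherited by subgroups and quotients. An extension of groups of types $(c,r)$ and $(c',r')$ is of type $(cc',r+r')$. After trivial factors are deleted the series has at most $r+\log_2c$ steps.

\begin{lemma}
\label{lemma:lie}
Let $K$ be a compact Lie group whose maximal torus has dimension $t$. There is a constant $c$ such that all finite subgroups of $K$ are of type $(c,t)$.
\end{lemma}

\begin{proof}
Embed $K$ in a unitary group with diagonal torus $T$. By Jordan's theorem a finite subgroup of $K$ has an abelian normal subgroup $A$ of bounded index. It lies in $K\cap uTu^{-1}$ for some unitary $u$. These intersections form a semialgebraic family, so they have a bounded number of components. Hence a subgroup of bounded index in $A$ lies in a torus of $K$ and is a product of at most $t$ cyclic groups.
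\end{proof}

\section{Finite groups of isometries}
\label{section:isometries}

\subsection{Spaces of nonnegative Ricci curvature}

Fix an integer $N\geq1$. In this section a \textit{space} is a point or an $\mathrm{RCD}(0,N)$ metric measure space, that is, a space of nonnegative Ricci curvature and dimension at most $N$ in the synthetic sense. A rescaled space is again a space. Groups act by measure preserving isometries. Limits are pointed equivariant Gromov--Hausdorff limits with renormalized measures. Groups $K_i$ acting on pointed spaces $(Y_i,y_i)$ are called \textit{small} if for every $R$
$$\sup\{d(y,gy) : g\in K_i,\ y\in B_R(y_i)\}\to0 .$$
In that case $Y_i$ and $Y_i/K_i$ have the same limits. We need the following facts.

\begin{enumerate}
\item[(F1)] A sequence of pointed spaces with closed groups of isometries has a subsequence converging to a space with a closed group of isometries, and the quotients converge to the quotient \cite{FY,GMS}.

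\item[(F2)] A space $Y$ has a dimension $\dim Y\leq N$: at almost every point every tangent cone is $\R^{\dim Y}$. Such points are called \textit{regular}. Only a point has dimension $0$ \cite{MN,BS}.

\item[(F3)] The isometry group of a space is a Lie group, and the fixed set of a nontrivial isometry has measure zero \cite{Sosa,GSR}. The quotient of a space by a compact group is a space \cite{GKMS}.

\item[(F4)] Let $b:Y\to\R^k$ be a submetry, i.e.\ a map that takes each ball onto the ball of the same radius. Then $Y=\R^k\times Y'$ for a space $Y'$, and $b$ is the projection. (Lines lift through $b$, so this is the splitting theorem \cite{Gig} applied $k$ times.) The quotient map by a closed group of isometries is a submetry.

\item[(F5)] If $(Y_i,y_i)$ converges to $\R^k$, then there are subsets $E_i\subset B_1(y_i)$ of positive measure such that, for any $z_i\in E_i$ and any $\lambda_i\to\infty$, every limit of the rescaled spaces $(\lambda_iY_i,z_i)$ splits off a factor $\R^k$. This is the propagation of harmonic splitting maps to small scales; see \cite{BPS,DSZZ}.

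\item[(F6)] Suppose that finite groups $K_i$ converge to a compact Lie group $K$ and that the orbits of the base points have bounded diameter. Then for large $i$ the maps $K_i\to K$ realizing the convergence can be chosen to be homomorphisms \cite{Harv}. Their kernels are then small.
\end{enumerate}

\subsection{A bound on the type}

The statement we need is the following.

\begin{theorem}
\label{theorem:isometries}
There is a constant $c$, depending only on $N$, such that every finite group acting faithfully on a space is of type $(c,N)$.
\end{theorem}

It is a weak relative of the Margulis lemma of Kapovitch and Wilking \cite{KW} and of its extension to RCD spaces \cite{DSZZ}. Those theorems concern fundamental groups, while our actions need not be free, so we include a proof. It follows the induction on scales used in \cite{FY,KW,DSZZ}. We begin with actions of tori.

\begin{lemma}
\label{lemma:torus}
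If a compact torus $T$ acts faithfully on a space $Y$, then $\dim Y\geq\dim T$.
\end{lemma}

\begin{proof}
We use induction on $\dim T$. A torus has countably many closed subgroups, so by (F3) almost every point has trivial stabilizer. Let $S\subset T$ be a circle. Then $T/S$ acts faithfully on the space $Y/S$, and it suffices to prove that $\dim Y>\dim Y/S$.

Choose a regular point $y$ with trivial stabilizer whose image in $Y/S$ is regular. Blowing up at $y$ we get, by (F1), a closed group $A$ of isometries of $\R^{\dim Y}$ with quotient $\R^{\dim Y/S}$. The orbit $Sy$ is connected and is not a point, so the $A$-orbit of the origin contains a point at distance $1$ from it. Now (F4) gives the strict inequality.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem:isometries}]
Otherwise there are finite groups $G_i$, acting faithfully on spaces $Y_i$, such that $G_i$ is not of type $(i,N)$. We pass to subsequences freely. Say that subgroups $K_i\subset G_i$ have \textit{depth} $k\geq1$ if, for some rescalings and base points $y_i$, the spaces $Y_i$ converge to $\R^k$ and the groups $K_i$ are small. By convention any sequence of subgroups has depth $0$. A depth is at most $N$.

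We claim that nontrivial groups $K_i$ of depth $k$ have normal subgroups $K_i'$ of some depth $k'>k$ such that $K_i/K_i'$ is of type $(c',k'-k)$, with $c'$ independent of $i$. Starting from $G_i$ and $k=0$, the claim leads to trivial groups in at most $N$ steps. So $G_i$ is of type $(c,N)$ with $c$ independent of $i$, which is a contradiction.

To prove the claim, choose a point $z_i$ not fixed by $K_i$ and let $\delta_i>0$ be the diameter of its orbit. If $k\geq1$ we make this choice with more care. The spaces $Y_i/K_i$ converge to $\R^k$, and by (F3) we can take $z_i\in B_1(y_i)$ over the set that (F5) provides for them. Then $\delta_i\to0$, because the $K_i$ are small.

Let $(Y,z,K)$ be a limit of $(\delta_i^{-1}Y_i,z_i,K_i)$. The orbit $Kz$ has diameter $1$, so $K$ is a compact Lie group. Let $t$ be the dimension of its maximal torus. By the choice of $z_i$ the quotient $Y/K$ splits off $\R^k$, which gives a $K$-invariant submetry $Y\to\R^k$. By (F4) we have $Y=\R^k\times Y'$. The group $K$ preserves the fibers of the projection to $\R^k$, so it acts through a faithful action on $Y'$. Since $Y'$ is not a point, lemma \ref{lemma:torus} shows that $k'=\dim Y$ satisfies
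$$k'\geq k+\max(1,t).$$

Let $K_i'$ be the kernel of the homomorphism $K_i\to K$ from (F6). By lemma \ref{lemma:lie} the group $K_i/K_i'$ is of type $(c',t)$, hence of type $(c',k'-k)$. Finally move the base points so that they converge to a regular point of $Y$, and rescale once more by factors tending to infinity. If these factors grow slowly enough, the spaces converge to $\R^{k'}$ and the groups $K_i'$ stay small. Thus they have depth $k'$.
\end{proof}

\section{Finite groups acting on varieties}
\label{section:varieties}

In this section and the next a point counts as a variety of general type. Our aim is the following result.

\begin{theorem}
\label{theorem:tower}
For every $k$ there is a constant $c$ with the following property. If a finite group $G$ acts faithfully on a variety $Y$ of dimension $k$, then there is a dominant equivariant rational map from $Y$ to a smooth projective $G$-variety $Y'$ of general type such that the kernel of the action on $Y'$ is of type $(c,2(k-\dim Y'))$.
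\end{theorem}

Here are the two recent theorems on which it rests.

\begin{enumerate}
\item[(A)] (\cite{OAI}; another proof is given in \cite[Theorem 1.1]{HJL}.) A projective klt pair $(Z,\Delta)$ with $K_Z+\Delta$ pseudo-effective has a good minimal model. In particular there is a birational map extracting no divisors to a projective klt pair $(Z',\Delta')$, where $\Delta'$ is the pushforward of $\Delta$ and $K_{Z'}+\Delta'$ is semiample of the same Iitaka dimension. Together with \cite{BDPP} this shows that a variety which is not uniruled has Kodaira dimension $\kappa\geq0$.

\item[(B)] (\cite[Corollary 1.2]{GSS}.) Let $W$ be a projective klt variety of dimension $m\geq2$. Let $\omega$ be a closed positive current with bounded potentials in a K\"ahler class, whose restriction to the smooth locus is a Ricci-flat K\"ahler metric. Then the metric completion of the smooth locus, with its volume measure, is an $\mathrm{RCD}(0,2m)$ space.
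\end{enumerate}

We first treat the varieties that will occur as fibers. The use of Margulis-type lemmas on singular K\"ahler spaces is due to Fu, Guo, Song and Wang \cite{FGSW}.

\begin{lemma}
\label{lemma:fibers}
For every $m$ there is a constant $c$ such that a finite group $G$ acting faithfully on a smooth projective variety $Y$ of dimension $m$ is of type $(c,2m)$, provided that $Y$ is rationally connected or $\kappa(Y)=0$.
\end{lemma}

\begin{proof}
Let $Y$ be rationally connected. By \cite{PS,Bir} the group $G$ has an abelian normal subgroup of index bounded in terms of $m$. By \cite[Corollary 11]{KZ} this subgroup is a product of at most $2m$ cyclic groups.

Let $\kappa(Y)=0$. Put $Z=Y/G$ and let $\Delta$ be the branch divisor with its standard coefficients $1-1/e$, so that $K_Y$ is the pullback of $K_Z+\Delta$. The pair $(Z,\Delta)$ is klt of Iitaka dimension $0$. Its model $(Z',\Delta')$ from (A) therefore has $K_{Z'}+\Delta'\sim_\Q0$. Let $W$ be the normalization of $Z'$ in $\C(Y)$. Every prime divisor of $Z'$ is a divisor of $Z$, with the same ramification index. Hence $K_W$ is the pullback of $K_{Z'}+\Delta'$. So $K_W\sim_\Q0$, and $W$ is klt by \cite[Proposition 5.20]{KM}.

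The group $G$ acts faithfully on $W$ and preserves an ample class. By \cite[Theorem 7.5]{EGZ} this class contains a unique Ricci-flat current as in (B), and by uniqueness it is $G$-invariant. Thus $G$ acts faithfully by measure preserving isometries on an $\mathrm{RCD}(0,2m)$ space (for $m=1$, on a flat torus). Theorem \ref{theorem:isometries} finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem:tower}]
We alternate rational quotients and Iitaka fibrations, as in Campana's decomposition of the core \cite{Cam}, and use induction on $k$. We may assume that $Y$ is smooth and projective. If it is of general type, take $Y'=Y$. Otherwise let $Y\dashrightarrow Y_1$ be the maximal rationally connected fibration if $Y$ is uniruled, and the Iitaka fibration, which exists by (A), if it is not. In both cases $\dim Y_1<k$ and the subfield $\C(Y_1)$ is $G$-stable. After an equivariant resolution we have an equivariant morphism of smooth projective varieties.

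Let $G_1$ be the kernel of the action on $Y_1$. It acts faithfully on a very general fiber, which is rationally connected or has $\kappa=0$. By lemma \ref{lemma:fibers} it is of type $(c_1,2(k-\dim Y_1))$, with $c_1$ bounded in terms of $k$. Apply the induction hypothesis to the action of $G/G_1$ on $Y_1$. The kernel of $G$ on the resulting $Y'$ is an extension of a group of type $(c_2,2(\dim Y_1-\dim Y'))$ by $G_1$.
\end{proof}

\section{Finitely many fibrations control all coverings}
\label{section:finiteness}

One cannot expect all compressible coverings of a variety to be pulled back along finitely many fibrations.

\begin{example}
\label{example:cyclic}
Let $A$ be a simple abelian variety of dimension at least $2$ and let $\chi:\pi_1(A)\to\Z$ be a surjection. The covering given by $\chi$ modulo $m$ is obtained by extracting an $m$-th root of a rational function, so it has essential dimension at most $1$. But every subvariety of positive dimension generates $A$. So for any fibration $f$ with positive-dimensional fibers $\chi(H_f)\neq0$, and $f$ serves only finitely many $m$.
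\end{example}

The next theorem says that polycyclic phenomena of this kind are the only obstacle.

\begin{theorem}
\label{theorem:finiteness}
For every $U$ there are a constant $c$ and a finite set $\mathcal F$ of fibrations of $U$ with the following property. For every surjection $\rho$ from $\pi_1(U)$ onto a finite group there is $f:U\dashrightarrow Z$ in $\mathcal F$ such that $\dim Z\leq\ed\rho$ and $\rho(H_f)$ is of type $(c,2(\ed\rho-\dim Z))$.
\end{theorem}

Two lemmas are needed. In both of them $X$ is a smooth projective compactification of $U$ whose boundary $D$ is a normal crossing divisor. The first bounds maps to varieties of general type by pulling back pluricanonical forms, a device familiar from \cite{Mae,Cam}.

\begin{lemma}
\label{lemma:sections}
There is a line bundle $L$ on $X$ with the following property. For every $\rho:\pi_1(U)\to G$ and every dominant equivariant rational map from $U_\rho$ to a smooth projective $G$-variety $Y'$ of general type, the subfield $\C(Y')^G\subset\C(X)$ is generated by ratios $t_1/t_0,\ldots,t_q/t_0$ of sections of $L$.
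\end{lemma}

\begin{proof}
Let $j=\dim Y'$; we may assume that $j\geq1$. Hacon, McKernan and Xu \cite[Theorem 1.4]{HMX} proved that there is a number $M_j$, depending only on $j$, for which the $M_j$-canonical map of the quotient pair of any such $Y'$ by a finite group is birational. In other words, there are $G$-invariant sections $\sigma_0,\ldots,\sigma_q$ of $M_jK_{Y'}$ whose ratios $\sigma_a/\sigma_0$ generate $\C(Y')^G$.

The pullback of $\sigma_a$ to $U_\rho$ is invariant, so it is a rational section on $X$ of
$$E_j=\left(\Omega^j_X(\log D)\right)^{\otimes M_j}.$$
We check that it has no pole along any prime divisor $P\subset X$. Over a general point of $P$ the normalization of $X$ in $\C(U_\rho)$ is smooth and its map to $Y'$ is regular. In local coordinates it is given by $x_1=w^e$, where $e=1$ unless $P\subset D$. Since $dw/w=dx_1/(ex_1)$, regular forms upstairs are sections of the pullback of $\Omega^j_X(\log D)$. This proves regularity along $P$. So the $\sigma_a$ are global sections of $E_j$, and $\sigma_0\neq0$ because the map is dominant.

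Choose $L$ so ample that each of the finitely many bundles $E_j$, $1\leq j\leq\dim X$, embeds in a direct sum of copies of $L$. Choose a summand in which $\sigma_0$ has a nonzero component, and let $t_a$ be the component of $\sigma_a$ in that summand. Then $t_a/t_0=\sigma_a/\sigma_0$.
\end{proof}

\begin{lemma}
\label{lemma:hardt}
For a fixed line bundle $L$ on $X$, the fibrations determined by the maps $(t_1/t_0,\ldots,t_q/t_0)$ with $t_a\in H^0(X,L)$ give only finitely many subgroups $H_f\subset\pi_1(U)$.
\end{lemma}

\begin{proof}
We may take $q=\dim H^0(X,L)$. A general fiber of such a map is smooth and has the form
$$F_s=\{x\in U : s_0(x)\neq0,\ s_1(x)=\ldots=s_q(x)=0\},\qquad s\in H^0(X,L)^{q+1},$$
and $H_f$ is the image of the fundamental group of any connected component of it. By Hardt's theorem \cite{Hardt} the space of parameters $s$ is a finite union of path-connected semialgebraic sets over each of which the family $F_s$ is topologically trivial. Over one such set the inclusions $F_s\to U$ are homotopic to one another, and $F_s$ has finitely many components. So only finitely many subgroups occur up to conjugacy, and the groups $H_f$ are normal.
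\end{proof}

\begin{proof}[Proof of theorem \ref{theorem:finiteness}]
Take $L$ from lemma \ref{lemma:sections}. The fibrations of lemma \ref{lemma:hardt} give finitely many pairs $(\dim Z,H_f)$. Let $\mathcal F$ contain one fibration for each pair.

Given $\rho:\pi_1(U)\to G$, lemma \ref{lemma:ed} provides a faithful $G$-variety $Y$ of dimension $\ed\rho$ dominated by $U_\rho$. Apply theorem \ref{theorem:tower} to get $Y'$, and let $G'$ be the kernel of the action on $Y'$. Let $f:U\dashrightarrow Z$ be the fibration determined by $U\dashrightarrow Y'/G$, so that $\dim Z=\dim Y'$. The covering $U_\rho/G'\to U$ is generically pulled back from $Y'\to Y'/G$. Hence $\rho(H_f)\subset G'$, and $\rho(H_f)$ has the stated type. By lemma \ref{lemma:sections} some member of $\mathcal F$ has the same $\dim Z$ and the same $H_f$.
\end{proof}

\section{The Compression Problem}
\label{section:formulation}

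\subsection{Formulation}

Lemma \ref{lemma:ed} suggests comparing the essential dimension with the following number.

\begin{definition}
For a homomorphism from $\pi_1(U)$ to a group $\Gamma$, the \textbf{Shafarevich dimension} $\sh(U,\Gamma)$ is the least value of $\dim Z$ over the fibrations $f:U\dashrightarrow Z$ for which $H_f$ has finite image in $\Gamma$. For projective $X$ we put $\sh(X)=\sh(X,\hat\pi_1(X))$, where $\hat\pi_1$ is the profinite completion.
\end{definition}

By Koll\'ar's construction of the Shafarevich map \cite[Theorem 4.1]{Kol}, the number $\sh(X)$ is the dimension of the algebraic Shafarevich variety of $X$. Equivalently, $\dim X-\sh(X)$ is the largest dimension of a subvariety through a very general point whose normalization has fundamental group with finite image in $\hat\pi_1(X)$. In particular $\sh(X)$ does not change when $X$ is replaced by a connected covering. One says that $X$ has \textit{generically large} algebraic fundamental group if $\sh(X)=\dim X$.

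The Shafarevich dimension refers to one fibration that serves all coverings. Essential dimension allows a new fibration for each covering.

\begin{question}
\label{question:projective}
Does this freedom help? That is, can all coverings of $X$ have essential dimension smaller than $\sh(X)$?
\end{question}

Example \ref{example:cyclic} shows that it does help if $\hat\pi_1(X)$ is replaced by an arbitrary quotient.

\subsection{Congruence coverings}

Let $\mathbb H$ be a polarized variation of Hodge structure on $U$ with an underlying local system of lattices $\mathbb H_\Z$. Let $d$ be the dimension of the image of its period map. The local system $\mathbb H_\Z/m\mathbb H_\Z$ is a covering of $U$, the \textit{covering of level $m$}.

\begin{question}
\label{question:hodge}
Is the essential dimension of the covering of level $m$ at least $d$ for all large $m$?
\end{question}

Conjecture 1 of \cite{BF} asserts this for prime powers $m=p^\nu$ and for the \textit{essential dimension at $p$}. The latter is the least essential dimension that the covering acquires after a generically finite base change of degree prime to $p$.

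\section{Coverings of projective varieties}
\label{section:projective}

The answer to question \ref{question:projective} is negative for every $X$.

\begin{theorem}
\label{theorem:projective}
Every smooth projective variety $X$ has a covering of essential dimension at least $\sh(X)$. Moreover, there is a connected covering $X_1\to X$ such that the largest essential dimension of a covering of $X_1$ is exactly $\sh(X)$.

In particular, $X$ has generically large algebraic fundamental group if and only if every connected covering of $X$ has an incompressible covering.
\end{theorem}

Theorem \ref{theorem:finiteness} will give a fibration whose fibers have almost polycyclic image in $\hat\pi_1(X)$. The work that remains is to cut these fibers down, paying one dimension for every two cyclic factors.

Call a profinite group $P$ \textit{admissible} if it has a finite subnormal series of closed subgroups whose factors are finite or procyclic. Let $h(P)$ be the number of factors whose Sylow $2$-subgroup is infinite. A nontrivial closed subgroup of the group $\Z_2$ of $2$-adic integers has finite index, so by the Schreier refinement theorem $h(P)$ does not depend on the series. Closed subgroups and quotients of admissible groups are admissible. The function $h$ is additive in extensions and does not increase on passing to a closed subgroup.

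\begin{lemma}
\label{lemma:limit}
The inverse limit $P$ of a sequence of surjections between finite groups of type $(c,r)$ is admissible, and $h(P)\leq r$.
\end{lemma}

\begin{proof}
In each of the finite groups consider the marked series that exhibit its type and have exactly $r+\lfloor\log_2c\rfloor$ steps, repetitions being allowed. They form a finite nonempty set, and the surjections carry such series to such series. So there is a compatible system of them. Its limit is a series in $P$ whose marked factors are procyclic and whose other factors are finite.
\end{proof}

For a fibration $f$ of $X$ let $\overline H_f$ be the closure of the image of $H_f$ in $\hat\pi_1(X)$. The next lemma is a form of the relative Albanese construction. Its point is that the lattice it produces survives in the profinite completion.

\begin{lemma}
\label{lemma:albanese}
Let $f:X\dashrightarrow Z$ be a fibration with $\Hom(H_f,\Q)\neq0$. Then there are an integer $g\geq1$, a fibration $f_1:X\dashrightarrow Z_1$ with
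$$\dim Z<\dim Z_1\leq\dim Z+g,\qquad H_{f_1}\subset H_f,$$
and a continuous surjection $\overline H_f\to\Z_2^{2g}$ that vanishes on $\overline H_{f_1}$.
\end{lemma}

\begin{proof}
Blowing up does not change $\pi_1(X)$, so we may assume that $f$ is a morphism of smooth projective varieties. Let it be smooth over $Z^\circ$. Put $X^\circ=f^{-1}(Z^\circ)$, and let $F$ be a general fiber. The group $\pi_1(X^\circ)$ acts on $H^1(F,\Q)$ by monodromy. Let $W$ be the subspace of vectors fixed by the kernel of $\pi_1(X^\circ)\to\pi_1(X)$. On $\Hom(H_f,\Q)\subset H^1(F,\Q)$ the monodromy is induced by conjugation in $\pi_1(X)$. Hence $\Hom(H_f,\Q)\subset W$, and $W\neq0$.

The monodromy representation is semisimple, and the center of its endomorphism algebra consists of morphisms of Hodge structures \cite[4.2.6, 4.2.8]{Del}. Being the space of invariants of a normal subgroup, $W$ is a sum of isotypic components. So the projection onto $W$ is central, and $W$ is a subvariation of Hodge structure of weight one. Let $2g$ be its rank. The dual $V=W^*$ is a semisimple representation of $\pi_1(X)$ on which $H_f$ acts trivially. Let $\tau:\pi_1(F)\to V$ be the map dual to the inclusion of $W$. Its image $\Lambda$ is a lattice in $V$, stable under $\pi_1(X)$.

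View $\tau$ as an element of $H^1(F,V)$. It is invariant under monodromy, so it is a section of $R^1f_*V$ over $Z^\circ$. For a semisimple local system $V$ on $X$ the map
$$H^1(X,V)\to H^0(Z^\circ,R^1f_*V)$$
is onto. This is the global invariant cycle theorem with semisimple coefficients \cite{WY}, which also follows from the decomposition theorem of \cite{Sab}. Thus $\tau$ is the restriction of a cocycle $\theta:\pi_1(X)\to V$. As $\pi_1(X)$ is finitely generated, $\theta$ takes values in $e^{-1}\Lambda$ for some integer $e$. Together with the action on $\Lambda$ it defines a homomorphism
$$\pi_1(X)\to(e^{-1}\Lambda\otimes\Z_2)\rtimes GL(\Lambda\otimes\Z_2).$$
The target is profinite, so this homomorphism extends to $\hat\pi_1(X)$. It maps $\overline H_f$ onto $\Lambda\otimes\Z_2\cong\Z_2^{2g}$.

The subvariation $W$ defines a quotient $B\to Z^\circ$ of the relative Albanese scheme, of relative dimension $g$ \cite[4.4.3]{Del}. Choose a closed point $\xi$ on the generic fiber of $f$, of degree $\delta$. The rule $x\mapsto\delta[x]-[\xi]$ defines a rational map $X\dashrightarrow B$ over $Z$, which induces $\delta\tau$ on the first homology of $F$. Let $f_1:X\dashrightarrow Z_1$ be the fibration determined by this map. Then $\dim Z_1\leq\dim Z+g$, and $\dim Z_1>\dim Z$ because $\tau\neq0$. A general fiber of $f_1$ lies in a general fiber of $f$ and is mapped to a point of $B$. So $H_{f_1}\subset H_f$, and $\theta$ vanishes on $H_{f_1}$.
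\end{proof}

\begin{lemma}
\label{lemma:cutting}
If $f:X\dashrightarrow Z$ is a fibration and $\overline H_f$ is admissible, then
$$\sh(X)\leq\dim Z+h(\overline H_f)/2 .$$
\end{lemma}

\begin{proof}
We use induction on $\dim X-\dim Z$. There is nothing to prove if $\overline H_f$ is finite. Otherwise the first infinite factor in its series shows that an open subgroup $P\subset\overline H_f$ has an infinite procyclic quotient. Choose an open subgroup $\Pi\subset\hat\pi_1(X)$ with $\Pi\cap\overline H_f\subset P$. Replace $X$ by the covering corresponding to $\Pi$, and $f$ by the fibration that it determines there. This replaces $\overline H_f$ by $\Pi\cap\overline H_f$ and changes none of the three numbers in the statement.

Now $\overline H_f$ itself has an infinite abelian quotient. The finitely generated group $H_f$ is dense in it, so $\Hom(H_f,\Q)\neq0$. Lemma \ref{lemma:albanese} gives $f_1$ with $h(\overline H_{f_1})\leq h(\overline H_f)-2g$. By induction
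$$\sh(X)\leq\dim Z_1+h(\overline H_{f_1})/2\leq\dim Z+h(\overline H_f)/2 .$$
\end{proof}

\begin{proof}[Proof of theorem \ref{theorem:projective}]
Let $k$ be the largest essential dimension of a covering of $X$. Write $\hat\pi_1(X)$ as the inverse limit of a sequence of finite quotients $\rho_i$. In theorem \ref{theorem:finiteness} one fibration $f:X\dashrightarrow Z$ serves infinitely many $i$, and for these $\rho_i(H_f)$ is of type $(c,2(k-\dim Z))$. The inverse limit of these groups is $\overline H_f$. Lemmas \ref{lemma:limit} and \ref{lemma:cutting} give $\sh(X)\leq k$.

Now let $f:X\dashrightarrow Z$ be a fibration with $\dim Z=\sh(X)$ and $\overline H_f$ finite. Let $X_1$ correspond to an open subgroup of $\hat\pi_1(X)$ meeting $\overline H_f$ trivially. The fibers of the induced fibration of $X_1$ have trivial image in $\hat\pi_1(X_1)$. By lemma \ref{lemma:ed} all coverings of $X_1$ have essential dimension at most $\sh(X)$. The first part, applied to $X_1$, shows that this value is attained. The last assertion follows from the first two.
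\end{proof}

For abelian coverings we can name the coverings that attain the bound. Koll\'ar and Zhuang asked for a geometric version of the result of \cite{FKW2} on mod $p$ homology coverings. They showed that the statement below can fail for a given prime $m$ \cite[Example 18]{KZ}.

\begin{corollary}
Let $a:X\to A$ be the Albanese map. For all sufficiently large integers $m$ the pullback to $X$ of the multiplication by $m$ on $A$ has essential dimension $\dim a(X)$.
\end{corollary}

\begin{proof}
The upper bound is clear. Let $\rho_m$ be the monodromy of this covering, and take $f:X\dashrightarrow Z$ from theorem \ref{theorem:finiteness}. A general fiber of $f$ is mapped into a translate of an abelian subvariety of dimension $g$, where $2g$ is the rank of the image of $H_f$ in $H_1(A,\Z)$. So $\dim a(X)\leq\dim Z+g$.

The group $\rho_m(H_f)$ has exponent dividing $m$ and order at least $m^{2g}/e$, where $e$ is the index of this image in its saturation. A group of type $(c,r)$ and of exponent dividing $m$ has order at most $cm^r$. Hence $g\leq\ed\rho_m-\dim Z$ as soon as $m>ce$. There are only finitely many $f$, hence finitely many $e$, to consider.
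\end{proof}

\section{Congruence coverings}
\label{section:congruence}

When the monodromy is far from solvable no Albanese construction is needed, the base may be quasi-projective, and one can say which coverings are deep enough.

\begin{theorem}
\label{theorem:free}
Let $\Gamma$ be a quotient of $\pi_1(U)$ in which every infinite normal subgroup contains a non-abelian free group. Then there is a finite set $S\subset\Gamma\smallsetminus\{1\}$ with the following property. If $\rho$ is a finite quotient of $\Gamma$ and $\rho(\gamma)\neq1$ for all $\gamma\in S$, then $\ed\rho\geq\sh(U,\Gamma)$. Equality holds if $\Gamma$ is torsion-free.
\end{theorem}

\begin{proof}
Take $c$ and $\mathcal F$ from theorem \ref{theorem:finiteness}; we may assume that $c$ is an integer. For a group $P$ let $\Phi(P)$ be the subgroup generated by the $c!$-th powers of the elements of $[P,P]$. This operation is monotone and commutes with surjections. If $P/P'$ is cyclic or has order at most $c$, then $\Phi(P)\subset P'$. So for $s=2\dim U+\lfloor\log_2c\rfloor$ the iterate $\Phi^s$ kills every group of type $(c,2\dim U)$. On the other hand, if $P$ is free and non-abelian, then $\Phi(P)$ is a nontrivial normal subgroup, so it is again free and non-abelian.

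Let $f:U\dashrightarrow Z$ be a member of $\mathcal F$ with $\dim Z<\sh(U,\Gamma)$. The image $\Gamma_f$ of $H_f$ in $\Gamma$ is infinite and normal. Hence $\Phi^s(\Gamma_f)$ contains an element $\gamma_f\neq1$. Let $S$ be the set of these elements. If $\ed\rho<\sh(U,\Gamma)$, then theorem \ref{theorem:finiteness} gives such an $f$ with $\rho(\Gamma_f)$ of type $(c,2\dim U)$, and so $\rho(\gamma_f)=1$.

The last assertion follows from lemma \ref{lemma:ed}, since a finite subgroup of a torsion-free group is trivial.
\end{proof}

\begin{remark}
\label{remark:tits}
The hypothesis holds for a subgroup $\Gamma\subset GL_r(\C)$ whose Zariski closure has semisimple identity component. Indeed, the Zariski closure of an infinite normal subgroup then has a nontrivial semisimple identity component. So the subgroup is not virtually solvable, and it contains a non-abelian free group by the Tits alternative \cite{Tits}.
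\end{remark}

We can now answer question \ref{question:hodge}. The variation is not assumed to come from geometry.

\begin{theorem}
\label{theorem:hodge}
Let $\mathbb H$ be a polarized integral variation of Hodge structure on $U$ whose period image has dimension $d$. There is $m_0$ such that for every integer $m\geq m_0$ the covering of level $m$ has essential dimension at least $d$.
\end{theorem}

\begin{proof}
Let $\Gamma\subset GL_r(\Z)$ be the monodromy group. The identity component of its Zariski closure is semisimple (\cite[4.2.9]{Del}, \cite[\S7]{Sch}), so theorem \ref{theorem:free} applies. An element $\gamma\neq1$ of $GL_r(\Z)$ is trivial modulo $m$ for only finitely many $m$. Hence the covering of level $m$ has essential dimension at least $\sh(U,\Gamma)$ for all large $m$.

Suppose that $H_f$ has finite image in $\Gamma$ for a fibration $f:U\dashrightarrow Z$. On a covering of a general fiber $\mathbb H$ has trivial monodromy, so it is constant there by the theorem of the fixed part \cite[\S7]{Sch}. The period map is therefore constant on general fibers, and $d\leq\dim Z$. Thus $\sh(U,\Gamma)\geq d$.
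\end{proof}

\section{Almost all coverings of a locally symmetric variety of higher rank are incompressible}
\label{section:symmetric}

Let $\mathcal D$ be a bounded symmetric domain and let $\Gamma$ be a torsion-free lattice in the identity component of its automorphism group. Let $U=\Gamma\backslash\mathcal D$ with its quasi-projective structure. It may be compact, and $\Gamma$ need not be arithmetic.

\begin{theorem}
\label{theorem:symmetric}
There is a finite set $S\subset\Gamma\smallsetminus\{1\}$ such that a covering of $U$ is incompressible whenever each element of $S$ has nontrivial monodromy on it. If $\Gamma$ is irreducible and $\mathcal D$ has rank at least $2$, then all but finitely many connected coverings of $U$ are incompressible.
\end{theorem}

\begin{proof}
By the Borel density theorem and remark \ref{remark:tits}, theorem \ref{theorem:free} applies to $\Gamma$. If $H_f$ is finite, it is trivial, and a general fiber of $f$ lifts to $\mathcal D$. Bounded holomorphic functions on a smooth quasi-projective variety are constant, so this fiber is a point. Hence $\sh(U,\Gamma)=\dim U$, which proves the first assertion.

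In the second case the normal closure of each $\gamma\in S$ has finite index in $\Gamma$, by the normal subgroup theorem of Margulis \cite{Mar}. The subgroup of $\Gamma$ that defines a compressible connected covering contains one of these normal closures. There are finitely many such subgroups.
\end{proof}

\begin{example}
Let $K$ be a totally real field of degree $n\geq3$ and let $\Gamma$ be a torsion-free subgroup of finite index in $PSL_2(\mathcal O_K)$, so that $U$ is a Hilbert modular variety of dimension $n$. For all but finitely many primes of $K$ of degree one, reduction maps $\Gamma$ onto $PSL_2(\mathbf F_p)$. By theorem \ref{theorem:symmetric} all but finitely many of the resulting coverings have essential dimension $n$.

The Sylow subgroups of $PSL_2(\mathbf F_p)$ are cyclic or dihedral, so they have faithful representations of dimension at most $2$. Therefore these coverings have essential dimension at most $2$ at every prime. In particular theorems \ref{theorem:free} and \ref{theorem:symmetric} become false for essential dimension at a prime, and cannot be obtained by bounding it from below.
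\end{example}

\begin{remark}
The example does not contradict the conjecture of \cite{BF}, which concerns the reduction of the whole local system modulo $p^\nu$. Our proof does not reach that conjecture because the line bundle of lemma \ref{lemma:sections} is attached to $U$, and we have no control over it under base changes of unbounded degree.
\end{remark}

\end{document}
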